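\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Pm}{\mathcal{P}_{\min}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\CY}{\mathrm{CY}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\pr}{\mathrm{pr}}
\numberwithin{equation}{section}

\begin{document}

\title{Limits of Calabi-Yau metrics at nef classes of volume zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Ricci-flat K\"ahler metrics whose classes tend transversally to a nef class that need not be big or semiample. For every nef class on a compact hyperk\"ahler manifold we prove that the metrics converge, both as currents and in the Gromov-Hausdorff sense, to limits that depend only on the class. The same holds on any Calabi-Yau manifold if the class has numerical dimension one or contains a current with bounded potentials. We also show in all dimensions that the metrics shrink to a point exactly when the class is rigid, and that their potentials can be unbounded.
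\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Calabi-Yau manifold of dimension $n$, by which we mean a compact connected K\"ahler manifold with $c_1(X)=0$ in $H^2(X,\R)$. By Yau's theorem \cite{Ya}, each class $\beta$ in the K\"ahler cone $\K$ contains exactly one Ricci-flat K\"ahler form $\CY(\beta)$. Tosatti \cite{To1} studied these metrics as $\beta$ tends to a nef class $\alpha$. When $X$ is projective and $\alpha$ is a big real divisor class, he proved that they converge, smoothly away from a subvariety, to a closed positive current determined by $\alpha$. This was extended to all nef and big classes in \cite{BEGZ,CT}, and the contraction associated with such a class is constructed in \cite{HX}.

This paper is about removing the assumption that $\alpha$ is big. Two features of the big case are then lost: the limit can be too rough for smooth convergence off a subvariety to hold \cite{FT1}, and it can depend on the way $\alpha$ is approached (see \cite{FT2} and \cite[Theorem 3.1]{To4}). What remains is the following problem, which is \cite[Question 3.2(a),(b)]{To4} together with its metric counterpart from \cite{To3}.\\

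\noindent{\bf Question 1:} \emph{Let $\alpha$ be nef and $\beta\in\K$. As $t\to0^+$, do the metrics $\CY(\alpha+t\beta)$ converge as currents, and in the Gromov-Hausdorff sense? Are the limits independent of $\beta$?}\\

When $\alpha$ is the pullback of a K\"ahler class under a holomorphic fibration, convergence as currents is proved in \cite{To2}, local smooth convergence in \cite{HT}, and Gromov-Hausdorff convergence in the projective case in \cite{STZ}. Convergence as currents is automatic when $\alpha$ is \emph{rigid}, that is, when it contains only one closed positive current. Many rigid classes are known \cite{FT2,SSV}. However, Fu and Ouyang \cite{FO} recently found a nef class on a $K3$ surface that is neither rigid nor pulled back from a fibration. For irrational nonrigid classes of square zero on $K3$ surfaces they show that every subsequential Gromov-Hausdorff limit is an interval. To our knowledge, Question 1 has been open even for $K3$ surfaces.

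We need some terminology. A sequence of K\"ahler classes tends to $\alpha$ \emph{transversally} if it has the form
$$\alpha_j=\alpha+t_j\beta_j,\qquad t_j\to0^+,$$
with the $\beta_j$ in a compact subset of $\K$. This covers the rays in Question 1, and every $C^1$ path that leaves $\alpha$ with velocity in $\K$. The numerical dimension $\nu(\alpha)$ is the largest $l$ such that $\alpha^l\neq0$ in $H^{2l}(X,\R)$. By \cite{Be}, a finite unramified cover of $X$ is a product of a torus, of hyperk\"ahler manifolds (simply connected, with $H^{2,0}$ spanned by a symplectic form), and of simply connected projective manifolds of dimension at least $3$ with $H^{2,0}=0$. We call the last ones the \emph{strict factors}. The pullback of $\alpha$ is the sum of its components on the factors. The notion of \emph{full mass} used below is given in Definition \ref{def:full}.

\begin{thm}\label{main}
Let $X$ be a Calabi-Yau manifold and $\alpha$ a nef class. Assume one of the following:
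\begin{itemize}
\item[(a)] $X$ has no strict factor; for instance $X$ is hyperk\"ahler, or $n\leq2$;
\item[(b)] $\nu(\alpha)\leq1$;
\item[(c)] $\alpha$ contains a closed positive current with bounded potentials;
\item[(d)] more generally, the component of $\alpha$ on each strict factor is rigid or has full mass.
\end{itemize}
Then there are a closed positive current $\eta\in\alpha$ and a compact metric space $Z$, depending only on $\alpha$, such that for every sequence $\alpha_j$ tending to $\alpha$ transversally,
$$\CY(\alpha_j)\to\eta\ \text{ as currents},\qquad (X,\CY(\alpha_j))\to Z\ \text{ in the Gromov-Hausdorff sense}.$$
The current $\eta$ has minimal singularities, and the normalized potentials converge at every point of $X$.
\end{thm}

Thus Question 1 has a positive answer for all nef classes on all hyperk\"ahler manifolds. We do not settle it in general: a strict factor might carry a nef class with $2\leq\nu<\dim$ that is neither rigid nor of full mass. We know no such example, and return to this in section \ref{direc}. The next result needs no extra hypothesis.

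\begin{thm}\label{point}
For a nef class $\alpha$ on a Calabi-Yau manifold $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is rigid;
\item[(ii)] $\diam(X,\CY(\alpha_j))\to0$ for every sequence of K\"ahler classes $\alpha_j\to\alpha$;
\item[(iii)] $\diam(X,\CY(\alpha_j))\to0$ for one transversal sequence.
\end{itemize}
\end{thm}

The implication (iii)$\Rightarrow$(i) is due to Fu and Ouyang \cite[\S4]{FO}. They proved (i)$\Rightarrow$(ii) for $K3$ surfaces, using the structure theory of collapsed hyperk\"ahler $4$-manifolds. Our argument is different and works in every dimension.

The limit in \cite{To1} has continuous potentials. Whether the potentials stay bounded for an arbitrary nef class is another of the problems discussed in \cite{To4,FO}. They need not, so case (a) of Theorem \ref{main} is not contained in case (c).

\begin{thm}\label{unbounded}
There are a projective $K3$ surface and a nef class $\alpha\in H^{1,1}(X,\R)$ that contains no closed positive current with bounded potentials. The normalized potentials of $\CY(\alpha+t\beta)$ are unbounded as $t\to0^+$.
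\end{thm}

In the absence of a fibration there is no base on which to write a limit equation. We replace that equation by a variational inequality on the convex set of all closed positive currents in $\alpha$. Its solution is unique because the Ricci-flat metrics satisfy a uniform Poincar\'e inequality. To derive it we need to know that no Monge-Amp\`ere mass escapes into the polar set. On a hyperk\"ahler manifold the Ricci-flat metrics also solve a \emph{quadratic} equation, so only the mass of the current itself matters, and the Hodge index theorem shows that none of this is lost unless $\alpha$ is rigid. For the metric convergence, we use that all Ricci-flat K\"ahler metrics on $X$ have the same normalized volume form. Their Green operators act on a single Hilbert space, and we prove that they converge.

Section \ref{facts} contains the pluripotential theory. In section \ref{prelim} we collect estimates valid for all nef classes and prove Theorem \ref{point}. Theorem \ref{main} is proved in section \ref{limits}, and Theorem \ref{unbounded} is among the examples of section \ref{examples}. Section \ref{direc} lists what remains open.

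\section{Some facts from pluripotential theory}\label{facts}

We write $dd^c=\sqrt{-1}\partial\overline\partial$, and often use the same letter for a closed form and its class. Fix a K\"ahler form $\omega$, a nef class $\alpha$ and a smooth form $\theta\in\alpha$. Let $\Ps$ be the set of $\theta$-psh functions, and put $T_\psi=\theta+dd^c\psi$ for $\psi\in\Ps$. Let $\Pm$ be the convex subset of functions with minimal singularities: $\psi\in\Pm$ if every $\psi'\in\Ps$ satisfies $\psi'\leq\psi+C$ for some $C$. All the elements of $\Pm$ have the same polar set $N$, and the difference of two of them is a bounded function on $X\setminus N$.

We use the non-pluripolar product $\langle T_1\wedge\dots\wedge T_l\rangle$ of \cite{BT,BEGZ}. It is a closed positive current that puts no mass on pluripolar sets. It is multilinear, local in the plurifine topology, and equal to the Bedford-Taylor product when the potentials are bounded. For one current, $\langle T_\psi\rangle=\mathbf 1_{\{\psi>-\infty\}}T_\psi$. By \cite[Theorem 1.1]{DDL}, the mass $\int_X\langle T_{\psi_1}\wedge\dots\wedge T_{\psi_l}\rangle\wedge\omega^{n-l}$ does not decrease when the $\psi_i$ are replaced by less singular functions.

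\begin{defn}\label{def:full}
The class $\alpha$ has \emph{full mass in degree $r$} if $\int_X\langle T_\psi^r\rangle\wedge\omega^{n-r}=\alpha^r\cdot\omega^{n-r}$ for some $\psi\in\Ps$. It has \emph{full mass} if this holds for $r=\nu(\alpha)$.
\end{defn}

This is the case if $\Ps$ contains a bounded function, and also if $\alpha$ is big \cite{BEGZ}.

Suppose that $X$ is hyperk\"ahler, with $n=2m$ and symplectic form $\sigma$. The closed form $(\sigma\wedge\overline\sigma)^{m-1}$ is weakly positive, so its product with two positive $(1,1)$-forms is a positive measure. The quadratic form
$$q(\gamma)=\int_X\gamma^2\wedge(\sigma\wedge\overline\sigma)^{m-1},\qquad\gamma\in H^{1,1}(X,\R),$$
is a positive multiple of the Beauville-Bogomolov form and has signature $(1,h^{1,1}-1)$ \cite{Be}. Every class in the component of $\{q>0\}$ containing $\K$ is big; see \cite{Hu} and \cite[\S4]{Bo}.

\begin{lem}\label{movable}
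Let $\Gamma$ be a positive $dd^c$-closed current of bidimension $(1,1)$ on a compact K\"ahler manifold, with no mass on proper analytic subsets. Then $\int\Gamma\wedge\gamma\geq0$ for every smooth closed form $\gamma$ in a big class.
\end{lem}

\begin{proof}
By Demailly's regularization theorem \cite{De}, we have $\gamma+dd^c\rho\geq0$ for some $\rho$ that is smooth outside a proper analytic subset $\Sigma$ and tends to $-\infty$ along $\Sigma$. Let $\chi$ be smooth and convex, constant on $(-\infty,-1]$, with $\chi(s)=s$ for $s\geq1$. Then $\chi(\rho+M)$ is smooth and
$$\gamma+dd^c\chi(\rho+M)\geq(1-\chi'(\rho+M))\gamma\geq-C\,\mathbf 1_{\{\rho<1-M\}}\,\omega.$$
Integrate against $\Gamma$ and let $M\to\infty$.
\end{proof}

\begin{prop}\label{dichotomy}
Let $\alpha\neq0$ be nef and $n\geq2$. Assume that $X$ is hyperk\"ahler and $q(\alpha)=0$, or that $\nu(\alpha)=1$. Then $\alpha$ is rigid or has full mass in degree $1$.
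\end{prop}

\begin{proof}
Put $\Theta=(\sigma\wedge\overline\sigma)^{m-1}$ in the first case and $\Theta=\omega^{n-2}$ in the second, and let $q(x,y)=x\cdot y\cdot\Theta$. In both cases $q$ is Lorentzian on $H^{1,1}(X,\R)$ and $q(\alpha)=0$.

If $\alpha$ is not rigid, take $\psi_1,\psi_2\in\Ps$ whose difference is not constant, and set $\psi=\log(e^{\psi_1}+e^{\psi_2})\in\Ps$. Then
$$T_\psi\geq\frac{e^{\psi_1+\psi_2}}{(e^{\psi_1}+e^{\psi_2})^2}\,d(\psi_1-\psi_2)\wedge d^c(\psi_1-\psi_2),$$
where the right side is a measurable form. For smooth potentials this is a direct computation. In general it follows by local convolution and Fatou's lemma, because the $\psi_i$ lie in $W^{1,1}$. Hence $T_\psi$ has a nonzero absolutely continuous part, and $S=\langle T_\psi\rangle\neq0$.

Let $\gamma$ be the class of $S$. Both $\gamma$ and $\alpha-\gamma$ are pseudoeffective, so they pair nonnegatively with $\alpha$. As $q(\alpha)=0$, we get $q(\alpha,\gamma)=0$. Lemma \ref{movable}, applied to $S\wedge\Theta$ and the big classes $\gamma+\ve\omega$, gives $q(\gamma)\geq0$. Since $q$ is Lorentzian, $\gamma=c\alpha$, and $c>0$. The current $S/c$ lies in $\alpha$ and has no mass on pluripolar sets, so it equals its own non-pluripolar part.
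\end{proof}

From now on $X$ is Calabi-Yau. We denote by $\mu$ the normalized volume form of a Ricci-flat K\"ahler metric; it is the same probability measure for all of them. We shall treat two situations at once, with $\alpha\neq0$ in both.

\begin{itemize}
\item[(I)] The class $\alpha$ has full mass, and either $\alpha$ is big or $X$ is projective with $H^{2,0}(X)=0$. We put $p=n$, $\Theta=1$, $r=\nu(\alpha)$.
\item[(II)] $X$ is hyperk\"ahler, $q(\alpha)=0$, and $\alpha$ has full mass in degree $1$. We put $p=2$, $\Theta=(\sigma\wedge\overline\sigma)^{m-1}$, $r=1$.
\end{itemize}
Let $k=p-r$. For all K\"ahler classes $\beta_i$ we have
\begin{equation}\label{numdim}
\alpha^r\cdot\beta_1\cdots\beta_k\cdot\Theta>0,\qquad \alpha^l\cdot\beta_1\cdots\beta_{p-l}\cdot\Theta=0\quad(r<l\leq p).
\end{equation}
Moreover, if $\tilde\omega$ is Ricci-flat, $V=\tilde\omega^p\cdot\Theta$ and $\gamma$ is any real $(1,1)$-form, then
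\begin{equation}\label{equation}
\tilde\omega^p\wedge\Theta=V\mu,\qquad n\,\gamma\wedge\tilde\omega^{p-1}\wedge\Theta=(\tr_{\tilde\omega}\gamma)\,V\mu.
\end{equation}
This is clear in (I). In (II), $\sigma$ is parallel and the holonomy is $Sp(m)$ \cite{Be}. Thus at each point $\sigma=c\sum dz_{2i-1}\wedge dz_{2i}$ in a unitary coframe, with $c>0$ independent of the point. Expanding, $\tilde\omega\wedge\Theta$ is a constant multiple of $\tilde\omega^{n-1}$, which gives \eqref{equation}.

\begin{lem}\label{closed}
Assume {\rm(I)} or {\rm(II)}, and let $\psi_1,\dots,\psi_r\in\Pm$. Then $R=\langle T_{\psi_1}\wedge\dots\wedge T_{\psi_r}\rangle$ lies in the class $\alpha^r$. If $w$ is the difference of two elements of $\Pm$, then $wR\wedge\Theta$ is $dd^c$-closed.
\end{lem}

\begin{proof}
Choose smooth functions $\chi_i\leq0$ with $\theta+\omega/i+dd^c\chi_i>0$. For $\psi\in\Ps$ let $\psi^{(i)}=\max(\psi,\chi_i-i)$, a bounded $(\theta+\omega/i)$-psh function. Put
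$$R_i=\bigwedge_{l=1}^r\big(\theta+\omega/i+dd^c\psi_l^{(i)}\big).$$
By locality and multilinearity, $R_i\geq\mathbf 1_{O_i}R$, where $O_i=\bigcap_l\{\psi_l>-i\}$ increases to $X\setminus N$. The mass of $R_i$ tends to $\alpha^r\cdot\omega^{n-r}$, and the mass of $R$ is at least this number by hypothesis and monotonicity. Therefore $R_i\to R$ in the mass norm, and $R\in\alpha^r$.

For the second assertion we may assume $k\geq1$. Write $w=\psi'-\psi''$ and $w_i=\psi'^{(i)}-\psi''^{(i)}$. Then $|w_i|\leq\sup|w|$ and $w_i\to w$ off $N$, so $w_iR_i\to wR$. The current $dd^cw_i\wedge R_i\wedge\Theta$ is the difference of two positive currents, each of mass $(\alpha+\omega/i)^{r+1}\cdot\omega^{k-1}\cdot\Theta$. This tends to $0$ by \eqref{numdim}.
\end{proof}

For a K\"ahler form $\beta$ and $\psi_1,\dots,\psi_r\in\Pm$ we can now define probability measures
$$m_\beta(\psi_1,\dots,\psi_r)=\frac{\langle T_{\psi_1}\wedge\dots\wedge T_{\psi_r}\rangle\wedge\beta^k\wedge\Theta}{\alpha^r\cdot\beta^k\cdot\Theta},\qquad m_\beta(\psi)=m_\beta(\psi,\dots,\psi).$$
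They do not charge $N$. They depend on $\beta$, but the functions that we shall integrate do not detect this.

\begin{prop}\label{independent}
Assume {\rm(I)} or {\rm(II)}. If $w$ is the difference of two elements of $\Pm$, then $\int_Xw\,m_\beta(\psi_1,\dots,\psi_r)$ does not depend on $\beta$.
\end{prop}

\begin{proof}
We may assume $k\geq1$ and, after replacing $w$ by $aw+b$, that $0\leq w\leq1$. With $R$ as in Lemma \ref{closed}, put $\Gamma=wR\wedge\Theta$. Its pairing with $k$ closed $(1,1)$-forms depends only on their classes, and is nonnegative if these are nef. The same is true of $(1-w)R\wedge\Theta$. Let $L$ stand for $1$ if $k=1$, and for a product $L_1\cdots L_{k-1}$ of very ample classes if $k\geq2$. By \eqref{numdim},
\begin{equation}\label{null}
\Gamma\cdot\alpha\cdot L=0.
\end{equation}
We claim that, for $\gamma\in H^{1,1}(X,\R)$,
\begin{equation}\label{halfspace}
\alpha^r\cdot\gamma\cdot L\cdot\Theta>0\quad\Longrightarrow\quad\Gamma\cdot\gamma\cdot L\geq0.
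\end{equation}

In case (II), $q(\alpha+s\gamma)>0$ for small $s>0$, and $\alpha+s\gamma$ is big. Then \eqref{halfspace} follows from Lemma \ref{movable} and \eqref{null}.

In case (I), $X$ is projective and $H^{1,1}(X,\R)$ is spanned by divisor classes. Let $\Pi=\prod_i|L_i|$, which is a point if $k=1$. Let $\ell=\dim\Pi$, and let $H$ be a K\"ahler form in an ample class on $\Pi$. The universal complete intersection $W\subset X\times\Pi$ is a projective manifold of dimension $d=r+1+\ell$. The projection $\pr_1:W\to X$ is a submersion, and $(\pr_1)_*\pr_2^*H^\ell$ is cohomologous to a positive multiple of $L$. The class $\xi=\pr_1^*\alpha+\pr_2^*H$ is nef. Since $\alpha^{r+1}=0$ and $H^{\ell+1}=0$, we have
$$\xi^d=0,\qquad \xi^{d-1}\cdot\pr_1^*\gamma=c\,\alpha^r\cdot\gamma\cdot L>0$$
with $c>0$. Write $\pr_1^*\gamma=A-B$ with $A,B$ nef. For small $s>0$,
$$(\xi+sA)^d-d\,(\xi+sA)^{d-1}\cdot sB=ds\,\xi^{d-1}\cdot\pr_1^*\gamma+O(s^2)>0.$$
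By Siu's criterion \cite[Theorem 2.2.15]{La}, which passes to real classes by approximation, $\xi+s\,\pr_1^*\gamma$ is big. The current $\tilde\Gamma=\pr_1^*\Gamma\wedge\pr_2^*H^\ell$ is positive, $dd^c$-closed and of bidimension $(1,1)$. By Fubini's theorem it has no mass on proper analytic subsets of $W$. Also $\tilde\Gamma\cdot\xi=0$ by \eqref{null}. Lemma \ref{movable} gives $\tilde\Gamma\cdot\pr_1^*\gamma\geq0$, which is \eqref{halfspace}.

A linear form that is nonnegative on the half-space where another is positive is a multiple of it. So the ratio of $\Gamma\cdot L_1\cdots L_k$ to $\alpha^r\cdot L_1\cdots L_k\cdot\Theta$ does not depend on $L_k\in\K$. If $k=1$ we are done. Otherwise, by symmetry, the ratio is constant on $k$-tuples of very ample classes, and hence on $\K^k$ by homogeneity and density.
\end{proof}

\section{Preliminary estimates}\label{prelim}

In this section $X$ is any Calabi-Yau manifold and $\alpha$ is any nef class. Let $\omega_j$ be Ricci-flat metrics whose classes tend to $\alpha$, with distance functions $d_j$ and diameters $D_j$. The $D_j$ are bounded by \cite[Theorem 3.1]{To1}. Constants $C$ are independent of $j$, and $L^s$ norms are taken with respect to $\mu$. We set
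$$\Delta_j=\tr_{\omega_j}dd^c,\qquad \E_j(u,v)=\int_X\tr_{\omega_j}(du\wedge d^cv)\,\mu=-\int_Xu\,\Delta_jv\,\mu,\qquad\E_j(u)=\E_j(u,u).$$
Thus $\Delta_j$ is half the Riemannian Laplacian. Let $G_j=(-\Delta_j)^{-1}$, acting on the space $L^2_0$ of functions of mean zero, and let $\mathsf H_j(\tau,x,y)$ be the kernel of $e^{\tau\Delta_j}$ with respect to $\mu$.

The estimates of Li and Yau \cite{LY1,LY2} and the Bishop-Gromov inequality give
\begin{equation}\label{poincare}
\Var(u):=\int_X\Big(u-\int_Xu\,\mu\Big)^2\mu\leq CD_j^2\,\E_j(u)
\end{equation}
and, for $0<\delta<1$ and $0<\tau\leq1$,
\begin{equation}\label{heat}
C_\delta^{-1}e^{-\frac{d_j^2}{(2-\delta)\tau}}\leq\mathsf H_j(\tau)\leq C_\delta\,\tau^{-n}e^{-\frac{d_j^2}{(2+\delta)\tau}}.
\end{equation}
For $\tau\geq1$ these imply $|\mathsf H_j(\tau)-1|\leq Ce^{-\tau/C}$. Writing $G_j=\int_0^\infty e^{\tau\Delta_j}d\tau$, we see that $G_j$ is uniformly bounded in the $L^1$, $L^2$ and $L^\infty$ operator norms. If $u$ is smooth and $\Delta_ju\geq-a$ with $a\geq 0$, then $u\leq e^{\tau\Delta_j}u+a\tau$, so
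\begin{equation}\label{mean}
\sup_Xu\leq C\tau^{-n}\|u_+\|_{L^1}+a\tau,\qquad0<\tau\leq1.
\end{equation}
By decreasing approximation \cite{BK}, this also holds with $a=n$ for every $\omega_j$-psh function $u$.

Choose smooth forms $\theta_j\in[\omega_j]$ converging smoothly to $\theta$, and write
$$\omega_j=\theta_j+dd^c\vp_j,\qquad\int_X\vp_j\,\mu=0.$$
These are the normalized potentials of the introduction. Any sequence of $\theta_j$-psh functions $u_j$ of mean zero has a subsequence converging in $L^1$ to some $u\in\Ps$. Along it, $\limsup u_j\leq u$ at every point, by Hartogs' lemma \cite[Theorem 3.2.13]{Ho}.

The next lemma lets us pass from solutions of the Poisson equation to $\omega_j$-psh functions.

\begin{lem}\label{linear}
Let $F$ be smooth, of mean zero, with $|F|\leq1$, and let $0<\ve\leq1/2$. There is a smooth $\omega_j$-psh function $v_j$ of mean zero such that
$$\|\Delta_jv_j+\ve F\|_{L^1}\leq C\ve^2,\qquad\|v_j-\ve G_jF\|_{L^1}\leq C\ve^2,\qquad v_j\leq C\ve,$$
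with $C$ independent of $j$, $F$ and $\ve$.
\end{lem}

\begin{proof}
Use Yau's theorem to solve $(\omega_j+dd^cv_j)^n=(1-\ve F)\omega_j^n$. The arithmetic-geometric mean inequality gives
$$n+\Delta_jv_j\geq n(1-\ve F)^{1/n}\geq n-\ve F-C\ve^2.$$
So $\Delta_j(v_j-\ve G_jF)=\Delta_jv_j+\ve F$ is at least $-C\ve^2$. Having mean zero, it has $L^1$ norm at most $2C\ve^2$. The second estimate follows on applying $G_j$. Then \eqref{mean} gives $v_j-\ve G_jF\leq C\ve^2$, whence the third.
\end{proof}

The use of heat kernels to compare Riemannian manifolds, as in the next lemma, goes back to \cite{BBG,KK}.

\begin{lem}\label{spectral}
{\rm(a)} Suppose that $\int_XF\,G_jF\,\mu$ converges for every smooth $F$ of mean zero. Then $d_j$ converges in measure on $X\times X$. The limit is determined by the limits of these integrals, and it vanishes if they all do.

{\rm(b)} If $d_j$ converges in measure on $X\times X$, then $(X,d_j)$ has a Gromov-Hausdorff limit, which depends only on $\lim d_j$. It is a point if $\lim d_j=0$.
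\end{lem}

\begin{proof}
(a) We first show that if $F_j$ are smooth, of mean zero and bounded by $1$, then $\{G_jF_j\}$ is precompact in $L^2$. Let $v_j$ be given by Lemma \ref{linear} for $F_j$ and $\ve$. Both $\vp_j$ and $\vp_j+v_j$ are $\theta_j$-psh, so $\{v_j/\ve\}$ is precompact in $L^1$, and $\|G_jF_j-v_j/\ve\|_{L^1}\leq C\ve$. As $\ve$ is arbitrary, $\{G_jF_j\}$ is totally bounded in $L^1$. It is also bounded in $L^\infty$, which proves the assertion.

By polarization, the hypothesis says that $G_j$ converges weakly to an operator $G\geq0$ on $L^2_0$. By what we have just shown, it converges strongly. On $L^2_0$ we have $e^{\tau\Delta_j}=h(G_j)$ for the continuous function $h(s)=e^{-\tau/s}$, $h(0)=0$. Hence $e^{\tau\Delta_j}\to h(G)$ strongly, and for fixed $\tau$ the bounded kernels $\mathsf H_j(\tau)$ converge weakly in $L^2(X\times X)$.

They are also precompact there. Indeed, expand $\mathsf H_j(\tau)=\sum e^{-\tau\lambda}e\otimes e$ in orthonormal eigenfunctions. By \eqref{heat}, $\sum e^{-\tau\lambda}\leq C(\tau)$. So the terms with $\lambda>\Lambda$ have a sum whose $L^2$ norm tends to $0$ as $\Lambda\to\infty$, uniformly in $j$, and the number of remaining terms is bounded in terms of $\Lambda$. The nonconstant eigenfunctions among these are uniformly bounded, again by \eqref{heat}, and satisfy $e=\lambda G_je$. They are therefore precompact in $L^2$.

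Thus $\mathsf H_j(\tau)$ converges in $L^2$, and so does $\log\mathsf H_j(\tau)$, by the lower bound in \eqref{heat}. Finally \eqref{heat} gives
$$|d_j^2+2\tau\log\mathsf H_j(\tau)|\leq C\delta+2\tau(\log C_\delta+n|\log\tau|).$$
Choosing $\delta$ and then $\tau$ small, we see that $d_j^2$ is a Cauchy sequence in $L^2$, with limit determined by $G$. If $G=0$, then $\mathsf H_j(\tau)\to1$ and the limit is $0$.

(b) Fix $\delta>0$. By Bishop-Gromov, each $(X,d_j)$ is covered by a bounded number of $\delta$-balls, each of $\mu$-measure at least $c(\delta)>0$. So there is $M$ such that, for every $j$, $M$ independent $\mu$-random points form a $2\delta$-net in $(X,d_j)$ with probability at least $3/4$. If $i,j$ are large, then with probability more than $1/2$ we have $|d_i-d_j|\leq\delta$ on all pairs of these points. Some choice of the points has all three properties, so the Gromov-Hausdorff distance between $(X,d_i)$ and $(X,d_j)$ is at most $5\delta$. The same argument compares two sequences with the same $\lim d_j$, and shows that $D_j\to0$ if this limit is $0$.
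\end{proof}

Suppose now that $[\omega_j]=\alpha+t_j\beta_j$ tends to $\alpha$ transversally. After passing to a subsequence, we may represent the $\beta_j$ by K\"ahler forms converging smoothly to a K\"ahler form $\beta$, take $\theta_j=\theta+t_j\beta_j$, and assume that $\vp_j\to\psi\in\Ps$ in $L^1$. We then say that the sequence is \emph{prepared}, with data $(\beta,\psi)$.

\begin{lem}\label{pointwise}
Let the sequence be prepared. For every $\psi'\in\Ps$, the functions $\psi'-\vp_j$ are $\omega_j$-psh and uniformly bounded above. Moreover $\vp_j\to\psi$ at every point, and $\psi\in\Pm$.
\end{lem}

\begin{proof}
We have $\omega_j+dd^c(\psi'-\vp_j)=T_{\psi'}+t_j\beta_j\geq0$, and \eqref{mean} gives $\psi'-\vp_j\leq C$. For $\psi'=\psi$, letting $j\to\infty$ and then $\tau\to0$ in \eqref{mean} gives $\psi\leq\vp_j+o(1)$ uniformly on $X$. Together with Hartogs' lemma, this proves pointwise convergence. It follows that $\psi'\leq\psi+C$.
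\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Assume (i), and take $F$, $\ve$, $v_j$ as in Lemma \ref{linear}. Both $\vp_j$ and $\vp_j+v_j$ converge to the only element of $\Ps$ of mean zero, so $v_j\to0$ in $L^1$. Hence $\limsup\|G_jF\|_{L^1}\leq C\ve$ for every $\ve$, and $G_jF\to0$. Lemma \ref{spectral} gives (ii). Clearly (ii) implies (iii).

For completeness we also prove that (iii) implies (i). Assume that the sequence is prepared, and let $\psi'\in\Ps$, $A>0$. The functions $g_j=\max(\psi'-\vp_j,-A)$ are uniformly bounded and satisfy $\Delta_jg_j\geq-n$, so $\E_j(g_j)\leq n\,\mathrm{osc}\,g_j\leq C$. By \eqref{poincare}, $\max(\psi'-\psi,-A)$ is constant almost everywhere. As $A$ is arbitrary, $T_{\psi'}=T_\psi$.
\end{proof}

\section{Convergence of the Ricci-flat metrics}\label{limits}

Until the proof of Theorem \ref{main} at the end of this section, we assume (I) or (II) and consider a prepared sequence with data $(\beta,\psi)$. By \eqref{numdim},
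\begin{equation}\label{volume}
V_j:=\omega_j^p\cdot\Theta=(1+o(1))\binom pr t_j^k\;\alpha^r\cdot\beta^k\cdot\Theta.
\end{equation}
Given $\psi'\in\Pm$, put $w=\psi'-\psi$, fix $A>\sup|w|$, and define
\begin{equation}\label{trunc}
g_j=\max(\psi'-\vp_j,-A),\qquad S_j=\omega_j+dd^cg_j.
\end{equation}
By Lemma \ref{pointwise}, the $g_j$ are uniformly bounded $\omega_j$-psh functions, and $g_j\to w$ at every point of $X\setminus N$. Below, all products of currents have bounded potentials unless they are in brackets, so integration by parts is allowed.

\begin{lem}\label{tv}
Let $S_{1,j},\dots,S_{p,j}$ be associated by \eqref{trunc} with $\psi_1,\dots,\psi_p\in\Pm$. Then, in total variation,
$$\frac1{V_j}S_{1,j}\wedge\dots\wedge S_{p,j}\wedge\Theta\longrightarrow\binom pr^{-1}\sum_{i_1<\dots<i_r}m_\beta(\psi_{i_1},\dots,\psi_{i_r}).$$
\end{lem}

\begin{proof}
Let $A_i$ be the constants used in \eqref{trunc}. On the plurifine open set $O_j=\bigcap_i\{\psi_i>\vp_j-A_i\}$, locality and multilinearity give
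$$\bigwedge_iS_{i,j}\wedge\Theta=\Big\langle\bigwedge_i(T_{\psi_i}+t_j\beta_j)\Big\rangle\wedge\Theta\geq t_j^k\sum_{i_1<\dots<i_r}\langle T_{\psi_{i_1}}\wedge\dots\wedge T_{\psi_{i_r}}\rangle\wedge\beta_j^k\wedge\Theta.$$
Call $\lambda_j$ the measure on the left in the statement, and $\lambda$ the one on the right. Since $\beta_j\geq(1-o(1))\beta$, \eqref{volume} shows that $\lambda_j\geq(1-o(1))\mathbf 1_{O_j}\lambda$. Each point outside $N$ lies in $O_j$ for all large $j$, so $\lambda(O_j)\to1$. As $\lambda_j$ and $\lambda$ are probability measures, the lemma follows.
\end{proof}

\begin{prop}\label{weak}
There is exactly one $\psi_\alpha\in\Pm$ of mean zero such that
\begin{equation}\label{vi}
\int_X(\psi'-\psi_\alpha)\big(\mu-m_\beta(\psi_\alpha)\big)\geq0\qquad\text{for all }\psi'\in\Pm.
\end{equation}
It does not depend on $\beta$, and $\psi=\psi_\alpha$ for every prepared sequence.
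\end{prop}

\begin{proof}
With the notation \eqref{trunc}, integration by parts gives
\begin{equation}\label{energy}
\frac1{V_j}\int_Xg_j\,(\omega_j^p-S_j^p)\wedge\Theta=\frac1{V_j}\sum_{i=0}^{p-1}\int_Xdg_j\wedge d^cg_j\wedge S_j^i\wedge\omega_j^{p-1-i}\wedge\Theta.
\end{equation}
By \eqref{equation}, Lemma \ref{tv} and dominated convergence, the left side tends to $\int_Xw\,(\mu-m_\beta(\psi'))$. Every term on the right is nonnegative, and the one with $i=0$ is $\E_j(g_j)/n$. From \eqref{poincare} we obtain $c>0$ such that
\begin{equation}\label{coercive}
\int_X(\psi'-\psi)\big(\mu-m_\beta(\psi')\big)\geq c\,\Var(\psi'-\psi)\qquad\text{for all }\psi'\in\Pm.
\end{equation}

We now use Minty's device \cite{Mi}. Apply \eqref{coercive} to $(1-s)\psi+s\psi'$, divide by $s$, and let $s\to0^+$. By multilinearity $m_\beta((1-s)\psi+s\psi')\to m_\beta(\psi)$ in total variation, so $\psi$ satisfies \eqref{vi}.

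If $\hat\psi\in\Pm$ is any solution of \eqref{vi} of mean zero, testing with $\psi$ gives
$$\int_X(\hat\psi-\psi)\big(\mu-m_\beta(\hat\psi)\big)\leq0.$$
Then \eqref{coercive} with $\psi'=\hat\psi$ forces $\hat\psi=\psi$. Finally, Proposition \ref{independent} shows that condition \eqref{vi} is the same for all $\beta$.
\end{proof}

We turn to the Green operators. We need to evaluate Dirichlet integrals in the limit, which requires replacing $\omega_j$ by currents to which Lemma \ref{tv} applies. We do this by iterating the Cauchy-Schwarz inequality, as in B\l ocki's stability argument \cite{Bl}. For $\psi'\in\Pm$ put
$$\tilde m_\beta(\psi')=\frac rp\,m_\beta(\psi',\psi,\dots,\psi)+\frac kp\,m_\beta(\psi).$$

\begin{lem}\label{dirichlet}
Let $g_j$ be as in \eqref{trunc}, and let $a_j$ be uniformly bounded $\omega_j$-psh functions. Then
$$\E_j(a_j,g_j)=n\int_Xa_j\big(\mu-\tilde m_\beta(\psi')\big)+o(1).$$
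\end{lem}

\begin{proof}
We may assume $p\geq2$, since for $p=1$ the claim is immediate from \eqref{equation} and Lemma \ref{tv}. Let $h_j=\max(\psi-\vp_j,-1)$ and $\omega_j'=\omega_j+dd^ch_j$; this is \eqref{trunc} for $\psi'=\psi$. We drop the index $j$ and put
$$R=\sum_{i=0}^{p-2}\omega'^{\,i}\wedge\omega^{p-2-i}\wedge\Theta,\qquad I(u,U)=\frac1V\int_Xdu\wedge d^cu\wedge U\wedge R.$$
Suppose that $u$ is $\omega$-psh and bounded, and that $U\in[\omega]$ is a closed positive current with bounded potentials. Integration by parts gives $I(u,U)\leq2(p-1)\sup|u|$. On the other hand, the left side of \eqref{energy} tends to $0$ when $\psi'=\psi$, so $I(h,\omega+\omega')\to0$.

By Stokes' theorem and the Cauchy-Schwarz inequality,
\begin{align*}
|I(h,S)-I(h,\omega)|&=\frac1V\Big|\int_Xdh\wedge d^cg\wedge(\omega'-\omega)\wedge R\Big|\\
&\leq I(h,\omega+\omega')^{1/2}\,I(g,\omega+\omega')^{1/2}\longrightarrow0.
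\end{align*}
So $I(h,S)\to0$. Since $(\omega^{p-1}-\omega'^{\,p-1})\wedge\Theta=-dd^ch\wedge R$, we deduce
\begin{align*}
\frac1V\Big|\int_Xa\,S\wedge(\omega^{p-1}-\omega'^{\,p-1})\wedge\Theta\Big|&=\frac1V\Big|\int_Xda\wedge d^ch\wedge S\wedge R\Big|\\
&\leq I(a,S)^{1/2}I(h,S)^{1/2}\longrightarrow0.
\end{align*}
By \eqref{equation}, it follows that
$$\E(a,g)=\frac nV\int_Xa\,(\omega-S)\wedge\omega^{p-1}\wedge\Theta=n\int_Xa\,\mu-\frac nV\int_Xa\,S\wedge\omega'^{\,p-1}\wedge\Theta+o(1).$$
Lemma \ref{tv} says that $V^{-1}S\wedge\omega'^{\,p-1}\wedge\Theta\to\tilde m_\beta(\psi')$ in total variation.
\end{proof}

Taking $a_j=g_j$, we find
\begin{equation}\label{Q}
\E_j(g_j)\longrightarrow Q(\psi'):=n\int_X(\psi'-\psi)\big(\mu-\tilde m_\beta(\psi')\big).
\end{equation}
By Propositions \ref{independent} and \ref{weak}, the function $Q$ is the same for all prepared sequences. Hence so is
$$\mathcal I(F)=\sup\Big\{2s\int_XF(\psi'-\psi)\,\mu-s^2Q(\psi')\ :\ s\geq0,\ \psi'\in\Pm\Big\}.$$

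\begin{prop}\label{green}
For every smooth $F$ of mean zero, $\int_XF\,G_jF\,\mu\to\mathcal I(F)$.
\end{prop}

\begin{proof}
Both sides are homogeneous of degree two, so we may assume $|F|\leq1$. Put $f_j=G_jF$ and $I_j=\int_XFf_j\,\mu$. The $I_j$ are bounded, so it is enough to treat a subsequence along which $I_j\to I$.

We have $I_j\geq2\int_XFu\,\mu-\E_j(u)$ for all $u\in W^{1,2}$. Taking $u=sg_j$ and using \eqref{Q} gives $I\geq\mathcal I(F)$.

For the other inequality, fix $0<\ve\leq1/2$ and let $v_j$ be given by Lemma \ref{linear}. Choose $C_0$ with $|f_j|\leq C_0$, and put $a_j=\max(v_j,-C_0\ve)$. Then $a_j$ is $\omega_j$-psh, $|a_j|\leq C\ve$, and $\|a_j-\ve f_j\|_{L^1}\leq C\ve^2$. Consequently
\begin{equation}\label{upper}
\E_j(a_j)=-\int_Xa_j\,\Delta_jv_j\,\mu\leq\ve\int_Xa_jF\,\mu+C\ve^3\leq\ve^2I_j+C\ve^3.
\end{equation}
Pass to a further subsequence along which $\vp_j+v_j\to\tilde\psi\in\Ps$ in $L^1$, and set
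$$\psi'=\max(\tilde\psi,\psi-C_0\ve)\in\Pm,\qquad w=\psi'-\psi.$$
Then $a_j\to w$ in $L^1$, so $\int_XFw\,\mu\geq\ve I-C\ve^2$. By Hartogs' lemma and Lemma \ref{pointwise}, we also have $\limsup a_j\leq w$ at every point outside $N$. Let $g_j$ be associated with this $\psi'$. Lemma \ref{dirichlet} and Fatou's lemma give
$$\liminf\E_j(a_j,g_j)\geq n\int_Xw\big(\mu-\tilde m_\beta(\psi')\big)=Q(\psi').$$
Since $\E_j(a_j)\geq2\E_j(a_j,g_j)-\E_j(g_j)$, \eqref{Q} and \eqref{upper} yield $Q(\psi')\leq\ve^2I+C\ve^3$. With $s=1/\ve$ we conclude that
$$\mathcal I(F)\geq2I-I-C\ve.$$
The constant does not depend on $\ve$, so $\mathcal I(F)\geq I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call a pair $(X,\alpha)$ \emph{good} if, along every transversal sequence, the Ricci-flat forms converge as currents and their distance functions converge in measure, to limits that depend only on $\alpha$. Every subsequence of a transversal sequence has a prepared subsequence. So Propositions \ref{weak} and \ref{green} and Lemma \ref{spectral}(a) show that $(X,\alpha)$ is good in cases (I) and (II). It is also good when $\alpha$ is rigid, by Theorem \ref{point}. This includes $\alpha=0$.

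If $X$ is hyperk\"ahler and $\alpha$ is not rigid, then either $q(\alpha)>0$ and we are in case (I), or $q(\alpha)=0$ and we are in case (II) by Proposition \ref{dichotomy}. So every nef class on a hyperk\"ahler manifold is good.

Let $X=\mathbb C^n/\Lambda$ be a torus. Taking $\theta$ translation invariant, the flat metrics satisfy $\omega_j\geq\theta$ and $\omega_j\to\theta$. Hence $d_j(x,y)\to\inf_{\lambda\in\Lambda}|x-y+\lambda|_\theta$, and again every nef class is good.

Now assume (d), and let $\pi:\tilde X\to X$ be the finite cover that splits as a product. Only the torus factor has $b_1\neq0$, so $H^{1,1}(\tilde X,\R)$ is the direct sum of the corresponding spaces for the factors. The components of $\pi^*\alpha_j$ tend transversally to those of $\pi^*\alpha$. By uniqueness, $\pi^*\CY(\alpha_j)$ is the product of the Ricci-flat metrics in these components. Each factor is good, since on a strict factor the class is rigid or satisfies (I). Squared distances add in a product, so $(\tilde X,\pi^*\alpha)$ is good. The distance between two points of $X$ is the least of the finitely many distances between their preimages, so $(X,\alpha)$ is good. Lemma \ref{spectral}(b) now provides the space $Z$, and Lemma \ref{pointwise} gives the last sentence of the theorem.

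It remains to see that (a), (b) and (c) each imply (d). For (a) there is nothing to prove. Under (b), the component on a strict factor is zero or has numerical dimension $1$, and Proposition \ref{dichotomy} applies. Under (c), pulling back a bounded potential and restricting it to a factor shows that each component has full mass.
\end{proof}

\section{Examples}\label{examples}

Let $f:X\to\mathbb P^1$ be an elliptic $K3$ surface and $\alpha$ the class of a fiber. The $\theta$-psh functions come from the base if $\theta$ does, and $f_*m_\beta(\psi)$ is the measure on $\mathbb P^1$ whose pullback is $T_\psi$. So \eqref{vi} is solved by $\eta=f^*f_*\mu$, which is the known limit \cite{To2}. We may regard \eqref{vi} as the form that this equation takes when there is no map $f$.

Next let $X$ be a $K3$ surface and $\alpha$ a nonrigid nef class with $\alpha^2=0$ that is not proportional to a rational class. Such classes exist on certain Kummer surfaces \cite[Theorem 1.4]{FO}. Combining Theorem \ref{main} with \cite[Corollary 1.3]{FO}, we see that the whole family $(X,\CY(\alpha+t\beta))$ converges to an interval, whose length is positive and depends only on $\alpha$.

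Our last example is the one in Theorem \ref{unbounded}. We vary the complex structure together with the class and use a semicontinuity argument, an idea that appears in \cite{SSV} in connection with rigidity. The standard facts about $K3$ surfaces can be found in \cite{Hu2}.

\begin{proof}[Proof of Theorem \ref{unbounded}]
Let $(X_b)_{b\in B}$ be the local universal family of a $K3$ surface with a primitive ample class $h$, over a small ball $B$. Fix a smooth trivialization of the family and K\"ahler forms in $h$ that vary smoothly with $b$. Consider the manifold
$$\mathcal M=\{(b,\alpha)\ :\ \alpha\in H^{1,1}(X_b,\R),\ \alpha^2=0,\ \alpha\cdot h=1\}.$$
The harmonic representative $\theta_{b,\alpha}$ of $\alpha$ depends smoothly on $(b,\alpha)$. Let $\mathcal M_l$ be the set of pairs for which there is a $\theta_{b,\alpha}$-psh function with values in $[-l,0]$. It is closed, as one sees by taking weak$^*$ limits in $L^\infty$. If $(b,\alpha)\in\mathcal M_l$, then restricting the potential to curves shows that $\alpha\cdot\delta\geq0$ for every effective class $\delta$ on $X_b$.

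We claim that $\mathcal M_l$ has empty interior. Fix $(b,\alpha)\in\mathcal M$. Rational isotropic vectors are dense in the isotropic cone of the $K3$ lattice. Each primitive isotropic vector $e$ is orthogonal to a vector $\delta_0$ of square $-2$, and then all the vectors $\delta_0+je$, $j\in\Z$, have square $-2$. We can therefore find integral classes $\delta_i$ with
$$\delta_i^2=-2,\qquad\delta_i\cdot h>0,\qquad x_i:=\frac{\delta_i}{\delta_i\cdot h}\longrightarrow\alpha.$$
Let $\sigma_{b'}$ be a holomorphic family of symplectic forms. The function $b'\mapsto\sigma_{b'}\cdot\alpha$ vanishes at $b$. Its differential there is nonzero by the local Torelli theorem, because $\alpha$ is not a multiple of $h$. By the implicit function theorem there are $b_i\to b$ with $\sigma_{b_i}\cdot\delta_i=0$. Then $\delta_i$ is effective on $X_{b_i}$, by Riemann-Roch.

Since $x_i^2<0$ and $x_i^2\to0$, the equation $x_i^2+2s+s^2h^2=0$ has a solution $s_i>0$ with $s_i\to0$. Put $\alpha_i=(x_i+s_ih)/(1+s_ih^2)$. Then $(b_i,\alpha_i)\in\mathcal M$ tends to $(b,\alpha)$, while
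$$(x_i+s_ih)\cdot x_i=-s_i-s_i^2h^2<0.$$
So $(b_i,\alpha_i)\notin\mathcal M_l$, which proves the claim.

The points $b$ with $\mathrm{Pic}(X_b)\neq\Z h$ form a countable union of proper analytic subsets of $B$. By Baire's theorem there is $(b,\alpha)\in\mathcal M$ that lies in no $\mathcal M_l$ and has $\mathrm{Pic}(X_b)=\Z h$. The surface $X_b$ has no $(-2)$-curves, so its K\"ahler cone is the positive cone and $\alpha$ is nef. Every potential of a closed positive current in $\alpha$ is unbounded. The normalized potentials of $\CY(\alpha+t\beta)$ converge pointwise to one of these, so their sup norms tend to infinity.
\end{proof}

\section{Further directions}\label{direc}

To answer Question 1 in full, it remains to treat a nonrigid, non-big nef class $\alpha$ with $\nu(\alpha)\geq2$ on a projective Calabi-Yau manifold with $H^{2,0}=0$. By Theorem \ref{main}, it would be enough to show that such a class has full mass. For rational classes this follows from the numerical semiampleness theorem of the recent preprint \cite{OAI}, which we have not used. So the issue concerns irrational classes. If full mass fails, the lower bound in the proof of Lemma \ref{tv} accounts for only part of the measure, and we have no control on the remainder.

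A second problem is to describe the limits along sequences that are tangent to the boundary of the K\"ahler cone. The example of \cite{FT2} shows that they can differ from $\eta$. Our argument stops at Lemma \ref{pointwise}, since a $\theta$-psh function need no longer be $\theta_j$-psh.

Finally, Proposition \ref{green} determines $Z$ from the currents in $\alpha$, but says little about its geometry. It would be interesting to know which spaces occur on hyperk\"ahler manifolds of dimension at least four.

\end{document}
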